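\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arcosh}{arcosh}

\title[Lipschitz bicombings of Teichm\"uller spaces]{On Lipschitz bicombings of Teichm\"uller spaces of surfaces of finite and infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
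We show that any two points of a quasiconformal Teichm\"uller space are joined by a canonical path, and that for the Teichm\"uller metric these paths behave like the segments of a normed space, up to a universal multiplicative constant. There is no additive error and no hypothesis on the surface, which may be closed, of infinite type, or the disc. It follows that all Teichm\"uller spaces satisfy Euclidean isoperimetric inequalities and Lipschitz extension theorems in every dimension, with constants independent of the surface. The paths are obtained by linear interpolation of the Codazzi tensors of minimal Lagrangian maps, and their stability comes from a maximum principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $S$ is a Riemann surface covered by the hyperbolic plane, $\T$ is its quasiconformal Teichm\"uller space, and $d$ is the Teichm\"uller distance. No bound is imposed on the topology or on the geometry of $S$. We treat the reduced and the non-reduced theories together; the definitions are in Section \ref{s:conformal}.

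Alessandrini, Liu, Papadopoulos, Su and Sun \cite{ALPSS} proved that if a surface of infinite type has a pants decomposition with lengths bounded above, then Fenchel-Nielsen coordinates give a locally bi-Lipschitz homeomorphism from its reduced Teichm\"uller space onto $\ell^\infty$. Fletcher \cite{Fletcher} had shown that every infinite-dimensional non-reduced Teichm\"uller space is locally bi-Lipschitz to $\ell^\infty$. These comparisons are local. The first one degenerates at large distances \cite{ALPS}, and a Fenchel-Nielsen segment can be exponentially longer than the distance between its endpoints (Example \ref{ex:FN}). One is led to ask how much of the geometry of a normed space holds globally in $\T$.

Most filling and extension arguments in normed spaces, and in spaces of nonpositive curvature, use only two properties of segments. We call a map $\sigma:\T\times\T\times[0,1]\to\T$ a \emph{$C$-conical bicombing} if $\sigma(x,y,0)=x$, $\sigma(x,y,1)=y$ and
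\begin{align}
d\big(\sigma(x,y,t),\sigma(x,y,t')\big)&\le C\,|t-t'|\,d(x,y),\label{eq:speed}\\
d\big(\sigma(x,y,t),\sigma(x',y',t)\big)&\le C\big((1-t)\,d(x,x')+t\,d(y,y')\big)\label{eq:conical}
\end{align}
for all values of the variables. For $C=1$ this is the notion of \cite{DL}; compare also \cite{Wenger}. Our main result is the following.

\medskip
\noindent{\bf Theorem \ref{th:main}.} {\it Every Teichm\"uller space, with its Teichm\"uller metric, has a $C$-conical bicombing $\sigma$, where $C$ is a universal constant. One can take $C=18000$. The bicombing satisfies $\sigma(x,y,t)=\sigma(y,x,1-t)$, it is equivariant under the modular group and compatible with coverings, and its paths are real-analytic.}
\medskip

Let us compare this with what is known for surfaces of finite type. Masur \cite{Masur} showed that the Teichm\"uller metric is not negatively curved in the sense of Busemann. Rafi \cite{Rafi} showed that Teichm\"uller geodesics with nearby endpoints need not fellow travel, so they cannot serve in Theorem \ref{th:main} for any value of $C$. Durham, Minsky and Sisto \cite{DMS}, and independently Haettel, Hoda and Petyt \cite{HHP}, constructed coarse bicombings of Teichm\"uller spaces of finite type; see also \cite{Durham}, and the unpublished construction of Kapovich and Rafi mentioned in \cite{DMS}. The three papers rest on the hierarchy of curve graphs of the surface. Their estimates have additive errors, and their constants depend on the topological type. They do not apply in infinite dimension, where we know of no earlier result of this kind, even for the universal Teichm\"uller space. In one respect they give more: their paths are quasi-geodesics, whereas \eqref{eq:speed} is only an upper bound.

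Theorem \ref{th:main} has the following consequences. The independence of the genus appears to be new even for loops in Teichm\"uller spaces of closed surfaces.

\medskip
\noindent{\bf Theorem \ref{th:filling}.} {\it For every $n\ge1$ there is a constant $C_n$, depending only on $n$, such that the following hold in every Teichm\"uller space $\T$.
\begin{enumerate}
\item Every $L$-Lipschitz map from the unit sphere of a normed space to $\T$ has a $4CL$-Lipschitz extension to the unit ball.
\item Every $L$-Lipschitz map from a subset of $\mathbb R^n$ to $\T$ has a $C_nL$-Lipschitz extension to $\mathbb R^n$.
\item Every integral $n$-cycle of mass $M$ in $\T$ bounds an integral current of mass at most $C_nM^{(n+1)/n}$.
\end{enumerate}}
\medskip

The paths are easy to describe. By a theorem of Bonsante and Schlenker \cite{BS}, due to Labourie \cite{Labourie} and Schoen \cite{Schoen} for closed surfaces, two points $x,y$ of $\T$ are represented in an essentially unique way by hyperbolic metrics $g$ and $g(b\,\cdot,b\,\cdot)$, where $b$ is a bounded positive Codazzi tensor of determinant one. Let $E$ be the identity tensor, and let $z_s(x,y)$ be the conformal class of
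\[
g(b_s\,\cdot,b_s\,\cdot),\qquad b_s=(1-s)E+sb,\qquad 0\le s\le1 .
\]
For closed surfaces and $s<1/2$, this is the \emph{smooth grafting} of Bonsante, Mondello and Schlenker \cite{BMS1,BMS2} with a different parameter. Our contribution is the estimates, of which the basic one is this.

\medskip
\noindent{\bf Theorem \ref{th:three}.} {\it For all $x,x',y,y'\in\T$ and $s\in[0,1]$,
\[
d\big(z_s(x,y),z_s(x',y')\big)\le 3\,d(x,x')+3\,d(y,y').
\]}

The closest earlier estimate is that of Choi, Dumas and Rafi \cite{CDR}. They proved by holomorphic methods that, on a given surface of finite type, grafting along a measured lamination is Lipschitz, uniformly in the lamination. Our argument is different. When $y$ moves, the variation of $b$ is the sum of a term which may be very large and of a term controlled by the maximum principle. The large term is an infinitesimal diffeomorphism for all the interpolating metrics at once, so it does not move any of the points $z_s$.

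The paper is organized as follows. Sections \ref{s:codazzi} and \ref{s:conformal} collect what we need on Codazzi tensors and on the Teichm\"uller norm. In Section \ref{s:ML} we compute the variation of $b$. In Section \ref{s:segments} we prove Theorem \ref{th:three} and bound the speed of $z_s$. Theorems \ref{th:main} and \ref{th:filling} are proved in Sections \ref{s:bicombing} and \ref{s:filling}. Section \ref{s:examples} explains why the classical paths cannot be used, and what is left open.

\section{Preliminaries on Codazzi tensors}\label{s:codazzi}

We write $g=\langle\cdot,\cdot\rangle$ for the metric of $\HH$, $\nabla$ for its connection, $dA$ for its area element and $J$ for the rotation by $\pi/2$. A \emph{tensor} is a field of endomorphisms of the tangent bundle, and $|\cdot|$ is the operator norm. For a vector field $V$, $\nabla V$ is the tensor $e\mapsto\nabla_eV$, and $\Hess u=\nabla\grad u$.

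Every tensor decomposes as $A=A^++A^-$, where $A^+$ commutes with $J$ and $A^-$ anticommutes with $J$. The part $A^-$ is symmetric and traceless, and $A$ is symmetric if and only if $\tr(JA)=0$. If $A$ is symmetric with eigenvalues $a_1\ge a_2$, then
\begin{equation}\label{eq:parts}
A^+=\tfrac12(a_1+a_2)E,\qquad |A^-|=\tfrac12(a_1-a_2).
\end{equation}
For symmetric $A$ and $B$ we have $\tr(JAB)=\tr(JA^-B^-)$ and $\tr(A^-B)=\tr(A^-B^-)$, hence
\begin{equation}\label{eq:trace}
|\tr(JAB)|\le2|A^-||B^-|,\qquad |\tr(A^-B)|\le 2|A^-||B^-|.
\end{equation}
A symmetric tensor $b$ of determinant one satisfies $bJb=J$.

Given a positive orthonormal frame $(e_1,e_2)$, we set
\[
DA=(\nabla_{e_1}A)e_2-(\nabla_{e_2}A)e_1 .
\]
A \emph{Codazzi tensor} is a symmetric tensor $A$ with $DA=0$.

\begin{lemma}\label{l:formulae}
Let $V$ be a vector field, $u$ a function, $A$ a tensor and $a$ a Codazzi tensor.
\begin{enumerate}
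\item $D(\nabla V)=JV$, $D(JA)=J\,DA$ and $D(uA)=u\,DA+AJ\grad u$. In particular, $\Hess u-uE$ is a Codazzi tensor.
\item $\dv(JaV)=\tr(Ja\nabla V)$.
\item If $a$ is positive, the metric $g_a=g(a\,\cdot,a\,\cdot)$ has connection $\nabla^aW=a^{-1}\nabla(aW)$, area element $\det a\;dA$ and curvature $-1/\det a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curvature tensor of $\HH$ is $R(e_1,e_2)=J$, which is the first formula. The other two formulae in (1) follow from $\nabla J=0$ and the Leibniz rule. In (2), the difference of the two sides is $\sum_i\langle J(\nabla_{e_i}a)V,e_i\rangle=-\langle V,Da\rangle=0$. In (3), the connection $\nabla^a$ preserves $g_a$, and it is torsion free because $Da=0$. Its curvature form is conjugate to that of $\nabla$, which gives the value of the curvature.
\end{proof}

Fix $\alpha\in(0,1)$. We denote by $C^{k,\alpha}$ the Banach space of functions, or of tensors, on $\HH$ whose $C^{k,\alpha}$ norms on unit balls are uniformly bounded.

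\begin{lemma}\label{l:elliptic}
Let $Lu=\tr(a\Hess u)+\langle W,\grad u\rangle-cu$, where the coefficients belong to $C^{k,\alpha}$, the tensor $a$ is symmetric and uniformly positive, and $c\ge1$. Then $L:C^{k+2,\alpha}\to C^{k,\alpha}$ is an isomorphism, and $\|u\|_\infty\le\|Lu/c\|_\infty$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to a point. The function $\psi=\log\cosh r$ is nonnegative and proper, with bounded gradient and Hessian. At a maximum point of $u-\varepsilon\psi$ we have $cu\le-Lu+O(\varepsilon)$. Therefore $u-\varepsilon\psi\le\|Lu/c\|_\infty+O(\varepsilon)$ everywhere. Letting $\varepsilon\to0$, and doing the same for $-u$, we get the inequality and the injectivity of $L$.

Given $f\in C^{k,\alpha}$, solve $Lu=f$ with zero boundary values on an exhausting sequence of balls. The solutions are bounded by $\|f/c\|_\infty$. By the interior Schauder estimates \cite[Chapter 6]{GT}, a subsequence converges to a solution in $C^{k+2,\alpha}$.
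\end{proof}

\begin{lemma}\label{l:regular}
Let $b$ be a bounded positive Codazzi tensor of class $C^2$ with $\det b=1$. Then $b$ is smooth, and all its covariant derivatives are bounded.
\end{lemma}

\begin{proof}
Every Codazzi tensor on $\HH$ has the form $\Hess u-uE$, see \cite{OS}. Take Klein coordinates $\xi$ centred at an arbitrary point, and set $\bar u=(1-|\xi|^2)^{1/2}u$. The Euclidean Hessian of $\bar u$ is $(1-|\xi|^2)^{1/2}g(b\,\cdot,\cdot)$, and its determinant is $(1-|\xi|^2)^{-2}$. On $\{|\xi|\le1/2\}$ this Hessian is bounded above and below in terms of $\|b\|_\infty$. After subtracting an affine function, $\bar u$ is thus a solution, bounded in $C^2$, of a uniformly elliptic Monge-Amp\`ere equation. The interior Evans-Krylov and Schauder estimates \cite[Chapters 17 and 6]{GT} bound all its derivatives at $0$ in terms of $\|b\|_\infty$.
\end{proof}

\section{Conformal structures and the Teichm\"uller norm}\label{s:conformal}

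Let $G$ be a discrete group of isometries of $\HH$. It may be trivial, and it may contain elements which reverse the orientation. Consider the $G$-invariant measurable conformal structures of bounded dilatation on $\HH$. Two of them are equivalent if some conformal homeomorphism between them extends to the identity of the circle at infinity. The set of classes is the Teichm\"uller space $\T(G)$, and
\[
d(x,y)=\tfrac12\inf\log K(\mathrm{id}:c\to c'),
\]
where $c,c'$ range over the representatives of $x,y$ and $K$ is the maximal dilatation.

If $S=\HH/G$, this is the non-reduced Teichm\"uller space of $S$, and it is also the reduced one when $S$ has no ideal boundary. If $S$ has an ideal boundary and non-abelian fundamental group, its reduced space, which is the space $\T_{qc}$ of \cite{ALPSS}, is $\T(G)$ for the group $G$ of all lifts of the identity and of the mirror symmetry of the Schottky double of $S$, see \cite{Earle}. From now on, a \emph{Teichm\"uller space} is any space $\T(G)$.

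The trivial group gives the universal Teichm\"uller space $\T_u$, whose distance we denote by $d_u$. We have $\T(G)\subset\T_u$ and $d_u\le d$. Coverings correspond to the inclusions $\T(G)\subset\T(G')$ for $G'\subset G$. A quasiconformal map which conjugates $G$ to another group of isometries induces an identification of the two Teichm\"uller spaces preserving $d$ and $d_u$. We call it a \emph{change of basepoint}. The elements of the modular group are of this form.

We use the following classical facts \cite{GL,OB}; for groups with reflections see also \cite{Earle}. The space $\T(G)$ is a real-analytic Banach manifold, and the projection from Beltrami coefficients is an analytic split submersion. A tangent vector $v$ at the class of a structure $c$ is represented by bounded $G$-invariant Beltrami differentials $\mu$ on $(\HH,c)$. Its norm $\|v\|$ is the infimum of $\|\mu\|_\infty$ over these. The distance $d$ is complete, and it is the length metric of this norm. The norm of $v$ in $\T_u$ is
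\[
\|v\|_u=\sup\Big|\int_{\HH}\mu\varphi\Big|,
\]
the supremum being over the holomorphic quadratic differentials $\varphi$ on $(\HH,c)$ with $\int_{\HH}|\varphi|=1$.

We regard Beltrami differentials as antilinear tensors. Each $v$ has a unique \emph{harmonic} representative $h_v$, that is, one which is a traceless Codazzi tensor for the hyperbolic metric of $c$. It is $G$-invariant and linear in $v$. In a uniformizing coordinate on the unit disc, its value at the origin is $\frac3\pi\int\mu\,dx\,dy$. Since any point can be placed at the origin,
\begin{equation}\label{eq:norms}
\|v\|_u\le\|v\|\le\|h_v\|_\infty\le3\|v\|_u .
\end{equation}

Let $\CC$ be the Banach space of $G$-invariant Codazzi tensors in $C^{2,\alpha}$, and let $\CC_+$ be the open convex cone of the uniformly positive ones. The Beltrami coefficient of $g_a$ is a rational function of $a$, so the map
\[
\Pi:\CC_+\to\T(G),\qquad \Pi(a)=[g_a],
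\]
is real-analytic.

\begin{lemma}\label{l:derivative}
Let $a\in\CC_+$, and let $\dot a\in\CC$ be of the form $\dot a=\nabla V+Aa$, where $V$ and $A$ are bounded and $G$-invariant. Then $d\Pi_a(\dot a)$ has a $G$-invariant representative $\mu$ with $|\mu|=|A^-|$ at every point.
\end{lemma}

\begin{proof}
The metric $g_{a+t\dot a}$ is obtained from $g_a$ by applying $E+ta^{-1}\dot a$ to both arguments. So $d\Pi_a(\dot a)$ is represented by the antilinear part, with respect to $g_a$, of
\[
a^{-1}\dot a=\nabla^aW+a^{-1}Aa,\qquad W=a^{-1}V .
\]
On each tangent plane, $a$ is an oriented isometry from $g_a$ to $g$. Hence the antilinear part of the second term is $a^{-1}A^-a$, and its $g_a$-norm is $|A^-|$.

The antilinear part of the first term is the bounded Beltrami differential $\bar\partial W$. If $\varphi$ is holomorphic and integrable, and $\eta$ has compact support, Stokes' formula gives
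\[
\Big|\int\eta\,\varphi\,\bar\partial W\Big|\le\|d\eta\|_\infty\|W\|_\infty\int|\varphi| ,
\]
with norms taken in $g_a$. This metric is complete, so we can let $\eta$ increase to $1$ with $\|d\eta\|_\infty\to0$. Thus $\int\varphi\,\bar\partial W=0$, and by \eqref{eq:norms} the differential $\bar\partial W$ represents the zero vector.
\end{proof}

The next lemma bounds the Teichm\"uller norm by local integrals of $|\mu|$ instead of its supremum.

\begin{lemma}\label{l:mean}
Let $\hat g$ be a smooth complete conformal metric on $(\HH,c)$ with curvature in $[-1,0]$, area element $d\hat A$ and balls $\hat B(p,r)$. If $\mu$ represents $v$, then
\[
\|v\|_u\le\frac{\sqrt e}{\pi}\,\sup_p\int_{\hat B(p,1)}|\mu|\,d\hat A .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be holomorphic, and write $|\varphi|=f\,d\hat A$. Away from the zeros of $\varphi$, the Laplacian of $\log f$ is twice the curvature, so it is at least $-2$. Let $r$ be the $\hat g$-distance to a point $q$. Since the curvature is nonpositive, $\Delta r\ge1/r$ and $\Delta(r^2/2)\ge2$. Hence $F=fe^{r^2/2}$ has a subharmonic logarithm, and is itself subharmonic. It follows that
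\[
\frac{d}{dr}\Big(\frac1r\int_{\partial\hat B(q,r)}F\Big)
=\frac1r\int_{\partial\hat B(q,r)}\Big(\partial_rF+\big(\Delta r-\tfrac1r\big)F\Big)\ge0 .
\]
So $\int_{\partial\hat B(q,r)}F\ge2\pi rF(q)$, and integrating over $0<r<1$ gives
\[
f(q)\le\frac{\sqrt e}{\pi}\int_{\hat B(q,1)}f\,d\hat A .
\]
Multiply by $|\mu(q)|$, integrate in $q$, and apply Fubini's theorem.
\end{proof}

\section{Minimal Lagrangian maps and their variation}\label{s:ML}

An orientation-preserving diffeomorphism $\Phi$ of $\HH$ is \emph{minimal Lagrangian} if it preserves area and its graph is a minimal surface in $\HH\times\HH$. Equivalently, the positive symmetric tensor $b$ defined by $\Phi^*g=g_b$ is a Codazzi tensor of determinant one; see \cite{Labourie,BMS1}. The map is quasiconformal exactly when $b$ is bounded.

\begin{theorem}[Bonsante-Schlenker {\cite[Theorem 1.4]{BS}}]\label{th:BS}
Every quasisymmetric homeomorphism of the circle is the boundary map of a unique quasiconformal minimal Lagrangian diffeomorphism of $\HH$.
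\end{theorem}

We set $\B=\{b\in\CC_+:\det b=1\}$. The eigenvalues of $b\in\B$ will be written $e^{\pm\rho}$ with $\rho\ge0$, so that
\[
\tr b=2\cosh\rho,\qquad|b^-|=\sinh\rho .
\]

The restriction $\Pi:\B\to\T(G)$ is a bijection. Indeed, for $b\in\B$ the metric $g_b$ is smooth, complete and hyperbolic. It is therefore $\Phi^*g$ for a quasiconformal minimal Lagrangian map $\Phi$, and $\Pi(b)$ determines the boundary map of $\Phi$ up to postcomposition by an isometry. So $\Pi$ is injective by Theorem \ref{th:BS}. Conversely, a point of $\T(G)$ gives a quasisymmetric map which conjugates $G$ to a group of isometries. Its minimal Lagrangian extension is equivariant, by uniqueness. The corresponding tensor is then $G$-invariant, and it lies in $\B$ by Lemma \ref{l:regular}.

The following proposition is the heart of the paper. Linearizations of the equations defining $\B$ are used for closed surfaces in \cite{BMS2}. What matters here is the bound \eqref{eq:max}, which does not depend on $b$.

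\begin{proposition}\label{p:variation}
The set $\B$ is a real-analytic submanifold of $\CC$, and $\Pi:\B\to\T(G)$ is a real-analytic diffeomorphism. Let $b\in\B$, and let $v$ be a tangent vector at $\Pi(b)$. The corresponding tangent vector to $\B$ has the form
\begin{equation}\label{eq:beta}
\beta=\nabla V+(h+\phi J)\,b,\qquad V=-bJ\grad\phi ,
\end{equation}
where $h$ is a symmetric traceless tensor, $\phi\in C^{4,\alpha}$ is a function, $h$, $\phi J$ and $V$ are $G$-invariant, and
\begin{equation}\label{eq:max}
\|\phi\|_\infty\le\|h\|_\infty\le3\|v\|_u .
\end{equation}
\end{proposition}

\begin{proof}
Consider $\det$ as a map from $\CC_+$ to the $G$-invariant functions in $C^{2,\alpha}$. Its derivative at $b\in\B$ is $\beta\mapsto\tr(b^{-1}\beta)$. On tensors $\Hess u-uE$ this is an operator of the type in Lemma \ref{l:elliptic}, so the derivative has a bounded right inverse. Hence $\B$ is a submanifold, with tangent space $\{\beta\in\CC:\tr(b^{-1}\beta)=0\}$.

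Let $h_v$ be the harmonic representative of $v$ on $(\HH,g_b)$, and set $h=b\,h_vb^{-1}$. This tensor is symmetric and traceless for $g$, and $\|h\|_\infty\le3\|v\|_u$ by \eqref{eq:norms}. By Lemma \ref{l:formulae}(3), the Codazzi equation for $h_v$ reads
\[
D(hb)=0 .
\]
The Cauchy estimates and Lemma \ref{l:regular} bound each derivative of $h$ by a multiple of $\|v\|$, the multiple depending on $b$.

Using Lemma \ref{l:elliptic}, let $\phi\in C^{4,\alpha}$ be the solution of
\begin{equation}\label{eq:phi}
\dv(b^{-1}\grad\phi)-(\tr b)\,\phi=-\tr(Jhb).
\end{equation}
By \eqref{eq:trace},
\[
\frac{|\tr(Jhb)|}{\tr b}\le|h|\tanh\rho\le|h| ,
\]
and \eqref{eq:max} follows from the same lemma. By uniqueness, $\phi$ is invariant under the elements of $G$ which preserve the orientation, and changes sign under the others, as $J$ does. Thus $\phi J$ and $V$ are invariant.

We check that the tensor $\beta$ defined by \eqref{eq:beta} is tangent to $\B$. First, by Lemma \ref{l:formulae}(1),
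\[
D\beta=JV+D(hb)+JbJ\grad\phi=0 .
\]
Next, $bJb=J$ gives $JV=b^{-1}\grad\phi$. So, by \eqref{eq:phi},
\[
\tr(J\beta)=\dv(b^{-1}\grad\phi)+\tr(Jhb)-\phi\tr b=0 ,
\]
and $\beta$ is symmetric. Finally, since $h+\phi J$ is traceless,
\[
\tr(b^{-1}\beta)=-\tr\nabla^b(J\grad\phi).
\]
This is minus the $g_b$-divergence of $J\grad\phi$. It vanishes because $g_b$ and $g$ have the same area form, which the field $J\grad\phi$ preserves.

The antilinear part of $h+\phi J$ is $h$. So the representative of $d\Pi_b(\beta)$ found in the proof of Lemma \ref{l:derivative} is $b^{-1}hb=h_v$, and $d\Pi_b(\beta)=v$. The map $v\mapsto\beta$ is linear and bounded. Therefore $\Pi|_{\B}$ is a split submersion. Being bijective, it is a diffeomorphism.
\end{proof}

\section{The quasiconformal dilatation along a Codazzi segment}\label{s:segments}

\begin{definition}
Let $x,y\in\T(G)$. Change the basepoint so that $x=[g]$, and let $b\in\B$ satisfy $\Pi(b)=y$. The \emph{Codazzi segment} from $x$ to $y$ is the path
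\[
z_s(x,y)=\Pi(b_s),\qquad b_s=(1-s)E+sb,\qquad 0\le s\le 1 .
\]
\end{definition}

By the uniqueness in Theorem \ref{th:BS}, the path does not depend on the choices made, it commutes with changes of basepoint, and it is the same in $\T(G)$ as in $\T_u$. For fixed $x$, it is real-analytic in $(s,y)$ by Proposition \ref{p:variation}. The inverse of a minimal Lagrangian map is minimal Lagrangian, so exchanging $x$ and $y$ replaces $(g,b)$ by $(g_b,b^{-1})$. Since $b\,(sE+(1-s)b^{-1})=b_s$, we get
\begin{equation}\label{eq:reverse}
z_s(x,y)=z_{1-s}(y,x).
\end{equation}

We write $g_s$ for $g_{b_s}$ and $dA_s$ for its area element. We have
\begin{equation}\label{eq:det}
\det b_s=(1-s)^2+s^2+2s(1-s)\cosh\rho\ \ge 1,
\end{equation}
so $g_s$ is a complete metric with curvature in $[-1,0)$.

\begin{lemma}\label{l:pointwise}
Fix $x$, and let $v$ be a tangent vector at $y$. The vectors $\partial_sz_s$ and $\partial_yz_s(v)$ have $G$-invariant representatives $\mu$ and $\nu$, respectively, with
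\[
|\mu|=\frac{\sinh\rho}{\det b_s},\qquad
|\nu|\le3\|v\|\,\frac{se^\rho}{1-s+se^\rho}.
\]
\end{lemma}

\begin{proof}
For $\mu$, apply Lemma \ref{l:derivative} with $V=0$ and $A=(b-E)b_s^{-1}$. This tensor is symmetric, and by \eqref{eq:parts},
\[
|A^-|=\frac12\Big(\frac{e^\rho-1}{1-s+se^\rho}-\frac{e^{-\rho}-1}{1-s+se^{-\rho}}\Big)=\frac{\sinh\rho}{\det b_s}.
\]

For $\nu$, Proposition \ref{p:variation} shows that the variation of $b_s$ is
\[
s\beta=\nabla(sV)+Ab_s,\qquad A=(h+\phi J)P,\qquad P=sb\,b_s^{-1}.
\]
The tensor $P$ is symmetric, with eigenvalues $p_\pm=se^{\pm\rho}/(1-s+se^{\pm\rho})\ge0$. We have $A^-=hP^++\phi JP^-$. By \eqref{eq:parts} and \eqref{eq:max},
\[
|A^-|\le\|h\|_\infty\Big(\frac{p_++p_-}2+\frac{p_+-p_-}2\Big)\le3\|v\|\,p_+ .
\]
We conclude by Lemma \ref{l:derivative}.
\end{proof}

\begin{theorem}\label{th:three}
For all $x,x',y,y'\in\T(G)$ and $s\in[0,1]$,
\[
d\big(z_s(x,y),z_s(x',y')\big)\le 3\,d(x,x')+3\,d(y,y').
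\]
\end{theorem}

\begin{proof}
Lemma \ref{l:pointwise} gives $\|\partial_yz_s(v)\|\le3\|v\|$. Integrating along paths, we see that $z_s$ is $3$-Lipschitz in $y$. By \eqref{eq:reverse}, it is also $3$-Lipschitz in $x$.
\end{proof}

We turn to the length of a Codazzi segment. The supremum of $|\mu|$ only bounds it in terms of $\|\rho\|_\infty$. Seppi's estimate for $\|\rho\|_\infty$ \cite{Seppi} is linear in the cross-ratio norm of the boundary map, which can be exponential in $d(x,y)$. We therefore use averages. For $p\in\HH$, let $r$ be the hyperbolic distance to $p$, and set
\[
\chi_p=\frac1{2\pi\cosh^2r},\qquad\text{so that}\qquad\int_{\HH}\chi_p\,dA=1 .
\]

\begin{lemma}\label{l:average}
Let $\delta=d_u(x,y)$. For every $p\in\HH$,
\[
\int\chi_p\cosh\rho\;dA\le\cosh12\delta,\qquad\int\chi_p\sinh\rho\;dA\le\sinh12\delta .
\]
\end{lemma}

\begin{proof}
We may take $G$ trivial. Write $\chi=\chi_p$ and $w=\cosh r$. Since $\Hess w=wE$,
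\[
\Hess\chi=\chi\,\big(-2E+6w^{-2}\,dw\otimes\grad w\big).
\]
As $|dw|\le w$, this gives $|(\Hess\chi)^-|\le3\chi$.

Consider the bounded linear functional $m(b)=\frac12\int\chi\tr b\;dA$. On $\B$ it equals $\int\chi\cosh\rho\;dA$. Since $\sinh^2\rho=(\cosh\rho-1)(\cosh\rho+1)$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:CS}
\int\chi\sinh\rho\;dA\le\sqrt{m(b)^2-1}.
\end{equation}

Let $\beta$ be as in \eqref{eq:beta}. Then $\tr\beta=\dv V+\tr(hb)$. We integrate by parts twice and use Lemma \ref{l:formulae}(2):
\[
\int\chi\dv V\,dA=-\int\langle Jb\grad\chi,\grad\phi\rangle\,dA=\int\phi\,\tr(Jb\Hess\chi)\,dA .
\]
There are no boundary terms, because $\phi$, $V$ and $b$ are bounded, $\chi$ and $|d\chi|$ are $O(e^{-2r})$, and circles have length $O(e^r)$. By \eqref{eq:trace}, \eqref{eq:max} and \eqref{eq:CS},
\[
|m(\beta)|\le\big(3\|\phi\|_\infty+\|h\|_\infty\big)\int\chi\sinh\rho\;dA\le12\,\|v\|_u\sqrt{m(b)^2-1}.
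\]
So for every $\varepsilon>0$ the function $\arcosh(m+\varepsilon)$, viewed on $\T_u$ through $\Pi$, is $12$-Lipschitz. At $x$ we have $b=E$ and $m=1$. Letting $\varepsilon\to0$ gives the first inequality, and the second follows from \eqref{eq:CS}.
\end{proof}

\begin{proposition}\label{p:speed}
Let $\delta=d_u(x,y)$, and let $v$ be a tangent vector at $y$. For $0<s<1$,
\begin{equation}\label{eq:all}
\|\partial_sz_s\|\le\frac1{2s(1-s)},\qquad\|\partial_yz_s(v)\|\le3\|v\| .
\end{equation}
For $0\le s\le1/2$,
\begin{equation}\label{eq:half}
\|\partial_sz_s\|\le150\sinh12\delta,\qquad\|\partial_yz_s(v)\|\le900\,s\cosh(12\delta)\,\|v\| .
\end{equation}
\end{proposition}

\begin{proof}
The inequalities \eqref{eq:all} follow from Lemma \ref{l:pointwise} and \eqref{eq:det}.

Let $s\le1/2$. Then $g_s\ge g/4$, so the unit $g_s$-ball about $p$ lies in the hyperbolic ball of radius $2$ about $p$. On that ball $2\pi\cosh^2(2)\,\chi_p\ge1$. Since $2\sqrt e\cosh^22<50$, Lemma \ref{l:mean} and \eqref{eq:norms} show that a tangent vector at $z_s$ with representative $\kappa$ has norm at most
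\[
150\,\sup_p\int\chi_p\,|\kappa|\,dA_s .
\]
By Lemma \ref{l:pointwise}, we have $|\mu|\,dA_s=\sinh\rho\;dA$ and
\[
|\nu|\,dA_s\le3\|v\|\,se^\rho(1-s+se^{-\rho})\,dA\le6s\|v\|\cosh\rho\;dA .
\]
Now \eqref{eq:half} follows from Lemma \ref{l:average}.
\end{proof}

\section{The bicombing}\label{s:bicombing}

It remains to choose the parametrization. For $\ell>0$ and $t\in[0,1]$, let
\[
s(t,\ell)=\frac{\sinh t\ell}{\sinh t\ell+\sinh(1-t)\ell}.
\]
This function extends analytically to $\ell=0$ by $s(t,0)=t$. We define
\[
\sigma(x,y,t)=z_{s(t,\ell)}(x,y),\qquad\text{where }\ \ell=24\,d_u(x,y).
\]
For $0<t<1$ it is convenient to use the parameters
\[
\lambda=\frac s{1-s}=\frac{\sinh t\ell}{\sinh(1-t)\ell},\qquad\tau=\log\lambda .
\]

\begin{lemma}\label{l:calculus}
Let $\ell>0$ and $0<t<1$.
\begin{enumerate}
\item $|\partial_\ell\tau|\le1$.
\item If $t\le1/2$, then $s\le1/2$, $\ \lambda\sinh(\ell/2)\le\sinh t\ell$, and $0<\partial_t\tau\le2\ell\coth t\ell$.
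\item If $t\le1/4$, then $\lambda\cosh(\ell/2)\le4t$.
\end{enumerate}
Assertions (1) and (3) extend to $\ell=0$ by continuity.
\end{lemma}

\begin{proof}
We have $\partial_\ell\tau=t\coth t\ell-(1-t)\coth(1-t)\ell$, and the function $a\mapsto a\coth a$ is $1$-Lipschitz. This gives (1). Assertion (2) follows from $t\le1/2\le1-t$ and $\partial_t\tau=\ell\coth t\ell+\ell\coth(1-t)\ell$. For (3), convexity gives $\sinh t\ell\le4t\sinh(\ell/4)$, while $\sinh(1-t)\ell\ge\sinh(3\ell/4)\ge\sinh(\ell/4)\cosh(\ell/2)$.
\end{proof}

\begin{theorem}\label{th:main}
On every Teichm\"uller space $\T(G)$, the map $\sigma$ is a $C$-conical bicombing with $C=18000$. It satisfies $\sigma(x,y,t)=\sigma(y,x,1-t)$, it is equivariant under the modular group and compatible with coverings, and its paths are real-analytic.
\end{theorem}

\begin{proof}
The symmetry follows from \eqref{eq:reverse} and $s(1-t,\ell)=1-s(t,\ell)$. Equivariance and compatibility with coverings hold for $z_s$ and for $d_u$, hence for $\sigma$. Analyticity in $t$ is clear.

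Since $ds/d\tau=s(1-s)\le\lambda$ and $12\delta=\ell/2$, Proposition \ref{p:speed} gives
\begin{equation}\label{eq:tau}
\|\partial_\tau z\|\le\tfrac12\quad(0<t<1),\qquad
\|\partial_\tau z\|\le150\,\lambda\sinh(\ell/2)\quad(0<t\le\tfrac12).
\end{equation}

We prove \eqref{eq:speed}. If $x=y$, the path is constant. Otherwise, let $0<t\le1/2$. By \eqref{eq:tau}, Lemma \ref{l:calculus}(2) and the inequality $\coth a\le1+1/\sinh a$,
\[
\|\partial_t\sigma\|\le2\ell\Big(1+\frac1{\sinh t\ell}\Big)\min\Big\{\frac12,\,150\sinh t\ell\Big\}\le301\,\ell\le7224\,d(x,y).
\]
By symmetry the same bound holds for $1/2\le t<1$, and \eqref{eq:speed} follows.

We prove \eqref{eq:conical}. Fix $x$ and $t\in(0,1)$, and let $y$ move along a piecewise $C^1$ path with velocity $v$. Along this path $\ell$ is Lipschitz, and $|\dot\ell|\le24\|v\|$ almost everywhere. By the chain rule and Lemma \ref{l:calculus}(1), the point $\sigma(x,y,t)$ moves on a Lipschitz path whose speed is almost everywhere at most
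\[
\|\partial_yz_s(v)\|+24\,\|\partial_\tau z\|\,\|v\| .
\]
By \eqref{eq:all} and \eqref{eq:tau}, this is at most $15\|v\|$, hence at most $60t\|v\|$ when $t\ge1/4$. When $t\le1/4$, we use \eqref{eq:half}, \eqref{eq:tau}, $s\le\lambda$ and Lemma \ref{l:calculus}(3), and we obtain the bound
\[
(900+24\cdot150)\,\lambda\cosh(\ell/2)\,\|v\|\le18000\,t\,\|v\| .
\]
Integrating, and taking the infimum over paths, we get
\[
d\big(\sigma(x,y,t),\sigma(x,y',t)\big)\le Ct\,d(y,y').
\]
By symmetry, $d(\sigma(x,y',t),\sigma(x',y',t))\le C(1-t)\,d(x,x')$. The triangle inequality completes the proof.
\end{proof}

We made no attempt to optimize $C$. The proof shows that $\sigma(x,y,t)$ is $15$-Lipschitz in each of $x$ and $y$.

\section{Lipschitz extensions and isoperimetric inequalities}\label{s:filling}

Integral currents and their mass $\mathbf M$ are understood in the sense of Ambrosio and Kirchheim \cite{AK}. They include the Lipschitz chains. We recall two results about a complete metric space $Y$.

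The first is the Whitney-type extension theorem, see \cite[Theorem 1.5]{LS}. Suppose that for $0\le k<n$ every $L$-Lipschitz map $S^k\to Y$ has a $cL$-Lipschitz extension to the ball. Then every $L$-Lipschitz map from a subset of $\mathbb R^n$ to $Y$ has a $c'L$-Lipschitz extension to $\mathbb R^n$, where $c'$ depends only on $c$ and $n$.

The second is Wenger's theorem \cite[Theorem 1.2]{Wenger}. Suppose that for $1\le k\le n$ every integral $k$-cycle $Z$ whose support has finite diameter $R$ has a filling of mass at most $cR\,\mathbf M(Z)$. Then every integral $n$-cycle $Z$ has a filling of mass at most $c'\mathbf M(Z)^{(n+1)/n}$, where $c'$ depends only on $c$ and $n$.

\begin{theorem}\label{th:filling}
For every $n\ge1$ there is a constant $C_n$, depending only on $n$, such that the following hold in every Teichm\"uller space $\T$.
\begin{enumerate}
\item Every $L$-Lipschitz map from the unit sphere of a normed space to $\T$ has a $4CL$-Lipschitz extension to the unit ball.
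\item Every $L$-Lipschitz map from a subset of $\mathbb R^n$ to $\T$ has a $C_nL$-Lipschitz extension to $\mathbb R^n$.
\item Every integral $n$-cycle of mass $M$ in $\T$ bounds an integral current of mass at most $C_nM^{(n+1)/n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f$ be a map as in (1), and fix a unit vector $\xi_0$. For $|\xi|=1$ and $0\le r\le1$, set $F(r\xi)=\sigma(f(\xi_0),f(\xi),r)$. By \eqref{eq:speed} and \eqref{eq:conical},
\[
d\big(F(r\xi),F(r'\xi')\big)\le CL\,r|\xi-\xi'|+2CL\,|r-r'| .
\]
We have $|r-r'|\le|r\xi-r'\xi'|$ and $r|\xi-\xi'|\le2|r\xi-r'\xi'|$. This proves (1), and (2) follows by the extension theorem.

For (3), let $Z$ be a $k$-cycle whose support has diameter $R$ and contains $x_0$. For $x$ in the support, the map $(t,x)\mapsto\sigma(x_0,x,t)$ is $CR$-Lipschitz in $t$ and $C$-Lipschitz in $x$. By the cone construction of \cite[Section 2]{Wenger}, which uses only these two bounds, the image of $[0,1]\times Z$ is a filling of $Z$ of mass at most $(k+1)C^{k+1}R\,\mathbf M(Z)$. Wenger's theorem now applies.
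\end{proof}

Inequalities \eqref{eq:speed} and \eqref{eq:conical} are unchanged by rescaling the distance, and they pass to ultralimits. Since $C$ is universal, the surface may vary along the sequence. This gives the following.

\begin{corollary}
Every ultralimit of a sequence of pointed and rescaled Teichm\"uller spaces has a $C$-conical bicombing. In particular, every asymptotic cone of a Teichm\"uller space, of finite or infinite dimension, is contractible.
\end{corollary}

\section{Examples and open questions}\label{s:examples}

The two examples below show that neither of the classical families of paths can replace the Codazzi segments.

\begin{example}\label{ex:FN}
Fenchel-Nielsen segments violate \eqref{eq:speed}, whatever their parametrization, and even under the upper-bound condition of \cite{ALPSS}. Let $\gamma$ be an interior curve of the pants decomposition, and let $T$ be the Dehn twist about $\gamma$. The Fenchel-Nielsen segment from $x$ to $T^nx$ passes in order through the points $T^kx$, $0\le k\le n$. Its Teichm\"uller length is therefore at least $n\,d(x,Tx)$.

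On the other hand, $T^n$ is realized in a flat collar of $\gamma$ by a shear $(\xi_1,\xi_2)\mapsto(\xi_1+cn\xi_2,\xi_2)$, whose dilatation is $O(n^2)$. Hence $d(x,T^nx)\le\log n+O(1)$.
\end{example}

\begin{example}
Teichm\"uller geodesics violate \eqref{eq:conical}. By \cite[Theorem D]{Rafi}, there is a Teichm\"uller space of finite type containing pairs of geodesic segments whose endpoints are at bounded distance and which do not fellow travel with any uniform constant. It also follows that Theorem \ref{th:main} is false with $C=1$. Indeed, \eqref{eq:speed} would then force the paths to be geodesics, and geodesics are unique in finite type.
\end{example}

Two questions are not settled here. We have not shown that every subarc of a Codazzi segment has length comparable to the distance between its own endpoints, up to an additive constant. Nor do we know whether some infinite-dimensional Teichm\"uller space is globally bi-Lipschitz homeomorphic to $\ell^\infty$. By Theorem \ref{th:filling}, such a homeomorphism cannot be ruled out by a failure of Lipschitz connectivity or of the Euclidean isoperimetric inequalities.

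\begin{thebibliography}{99}

\bibitem{ALPS} D. Alessandrini, L. Liu, A. Papadopoulos and W. Su, On local comparison between various metrics on Teichm\"uller spaces, Geom. Dedicata 157 (2012).

\bibitem{ALPSS} D. Alessandrini, L. Liu, A. Papadopoulos, W. Su and Z. Sun, On Fenchel-Nielsen coordinates on Teichm\"uller spaces of surfaces of infinite type, Ann. Acad. Sci. Fenn. Math. 36 (2011); arXiv:1003.0980.

\bibitem{AK} L. Ambrosio and B. Kirchheim, Currents in metric spaces, Acta Math. 185 (2000).

\bibitem{BMS1} F. Bonsante, G. Mondello and J.-M. Schlenker, A cyclic extension of the earthquake flow I, Geom. Topol. 17 (2013).

\bibitem{BMS2} F. Bonsante, G. Mondello and J.-M. Schlenker, A cyclic extension of the earthquake flow II, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem{BS} F. Bonsante and J.-M. Schlenker, Maximal surfaces and the universal Teichm\"uller space, Invent. Math. 182 (2010).

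\bibitem{CDR} Y.-E. Choi, D. Dumas and K. Rafi, Grafting rays fellow travel Teichm\"uller geodesics, Int. Math. Res. Not. (2012).

\bibitem{DL} D. Descombes and U. Lang, Convex geodesic bicombings and hyperbolicity, Geom. Dedicata 177 (2015).

\bibitem{Durham} M. G. Durham, Bicombing the mapping class group and Teichm\"uller space via stable cubical intervals, arXiv:2512.24136.

\bibitem{DMS} M. G. Durham, Y. N. Minsky and A. Sisto, Stable cubulations, bicombings, and barycenters in mapping class groups, Geom. Topol. 27 (2023).

\bibitem{Earle} C. J. Earle, Reduced Teichm\"uller spaces, Trans. Amer. Math. Soc. 126 (1967).

\bibitem{Fletcher} A. Fletcher, Local rigidity of infinite-dimensional Teichm\"uller spaces, J. London Math. Soc. 74 (2006).

\bibitem{GL} F. P. Gardiner and N. Lakic, \emph{Quasiconformal Teichm\"uller theory}, Amer. Math. Soc., 2000.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

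\bibitem{HHP} T. Haettel, N. Hoda and H. Petyt, Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity, Geom. Topol. 27 (2023).

\bibitem{Labourie} F. Labourie, Surfaces convexes dans l'espace hyperbolique et $\mathbb{CP}^1$-structures, J. London Math. Soc. 45 (1992).

\bibitem{LS} U. Lang and T. Schlichenmaier, Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions, Int. Math. Res. Not. (2005).

\bibitem{Masur} H. Masur, On a class of geodesics in Teichm\"uller space, Ann. of Math. 102 (1975).

\bibitem{OB} B. O'Byrne, On Finsler geometry and applications to Teichm\"uller spaces, in \emph{Advances in the theory of Riemann surfaces}, Ann. of Math. Studies 66, 1971.

\bibitem{OS} V. Oliker and U. Simon, Codazzi tensors and equations of Monge-Amp\`ere type on compact manifolds of constant sectional curvature, J. Reine Angew. Math. 342 (1983).

\bibitem{Rafi} K. Rafi, Hyperbolicity in Teichm\"uller space, Geom. Topol. 18 (2014).

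\bibitem{Schoen} R. Schoen, The role of harmonic mappings in rigidity and deformation problems, in \emph{Complex geometry (Osaka, 1990)}, Dekker, 1993.

\bibitem{Seppi} A. Seppi, Maximal surfaces in Anti-de Sitter space, width of convex hulls and quasiconformal extensions of quasisymmetric homeomorphisms, J. Eur. Math. Soc. 21 (2019).

\bibitem{Wenger} S. Wenger, Isoperimetric inequalities of Euclidean type in metric spaces, Geom. Funct. Anal. 15 (2005).

\end{thebibliography}

\end{document}
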